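\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\C{\mathcal C}
\def\B{\mathcal B}
\def\X{\mathcal X}
\def\I{\mathcal I}
\def\loc{{\rm loc}}
\def\one{\mathbf 1}

\title{Sharp regularization by noise for multidimensional stochastic wave equations with distributional drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We establish strong existence and path-by-path uniqueness for semilinear wave equations on $\R^d$, $d\ge2$, whose drift is a distribution in the H\"older--Besov space $\C^{-a}$. The noise is additive and white in time, with spatial covariance $|x|^{-\beta}$. For every $d$ there is an explicit $\beta_d<2$, equal to $3-\sqrt2$ when $d=2,3$, such that for $\beta_d\le\beta<2$ the equation is well posed for all drifts in $\C^{-a}$ if and only if $a<2/(3-\beta)$. For $d=2,3$ we obtain a nontrivial range of distributional drifts for every $\beta\in(1,2)$, and the Dirac drift for $\beta>3/2$. Earlier uniqueness results required a H\"older continuous drift and $d\le4$. The proof uses neither stochastic sewing nor a change of measure. It combines the oscillation of the stochastic convolution in space, at a fixed time, with Strichartz estimates.
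\end{abstract}

\section{Introduction}
\subsection{Problem and main result}
This paper deals with the stochastic wave equation
\begin{equation}\label{swe}
\left\{\begin{array}{ll}
\partial_t^2u=\Delta u+b(u)+\dot W, & (t,x)\in(0,1)\times\R^d,\vspace{1mm}\\
u(0)=u_0,\quad \partial_tu(0)=u_1,
\end{array}\right.
\end{equation}
in dimension $d\ge2$, when the drift $b$ is a distribution. The unknown takes values in $\R^n$, $n\ge1$. The components of $\dot W$ are independent centered Gaussian noises with covariance
\[
\delta_0(t-t')\,|x-x'|^{-\beta},\qquad 0<\beta<2 .
\]
This is the range in which the linear equation has a function-valued solution \cite{Dal}. We take $b$ in $\C^{-a}=B^{-a}_{\infty,\infty}(\R^n;\R^n)$, $a>0$, and allow a measurable dependence on $(t,x)$. Without noise, uniqueness already fails for $b={\rm sgn}$: both $t^2/2$ and $-t^2/2$ start from zero data.

Our main result is Theorem \ref{main}. Set
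\begin{equation}\label{astar}
\sigma_d=\min\Big\{\frac12,\frac4{d+5}\Big\},\qquad
a_*=\min\Big\{\frac2{3-\beta},\ \frac{2\sigma_d}{2-\beta}-1\Big\}.
\end{equation}
\emph{If $0<a<a_*$, then for all initial data in $L^2_\loc\times H^{-1}_\loc$ equation \eqref{swe} has a strong solution. It is path-by-path unique, and it is the limit of the solutions with mollified drift.} Uniqueness holds among the functions, adapted or not, which differ from the linear solution by a remainder of Sobolev regularity $(3-\beta)/2$ (Definition \ref{sol}).

The first number in the definition of $a_*$ is optimal. In Theorem \ref{sharp} we exhibit a drift in $\C^{-2/(3-\beta)}$ for which almost surely there is no solution. For $\beta>3-\sqrt2$ we also show that, beyond this exponent, classical solutions do not depend continuously on smooth drifts, so the obstruction is not due to our notion of solution. Let $\beta_d\in(1,2)$ be the root of
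\[
(2-\beta)(5-\beta)=2\sigma_d(3-\beta);\qquad \beta_2=\beta_3=3-\sqrt2 .
\]
For $\beta\ge\beta_d$ we have $a_*=2/(3-\beta)$. Hence \emph{in every dimension $d\ge 2$, and for $\beta_d\le\beta<2$, equation \eqref{swe} is well posed for all $b\in\C^{-a}$ if and only if $a<2/(3-\beta)$.} For $\beta<\beta_d$ we do not determine the threshold. The range $0<a<a_*$ is then nonempty exactly when $\beta>2-2\sigma_d$, which means $\beta>1$ if $d=2,3$, and we do not claim that it is optimal.

Regularization by noise is well developed for the stochastic heat equation, see \cite{GP} for measurable drifts and \cite{ABLM} for distributional ones. Much less is known for waves. In one space dimension, Masiero and Priola \cite{MP} obtained pathwise uniqueness for H\"older exponents larger than $2/3$, and related equations in the plane are studied in \cite{BHR,BDMP}.

The closest work, and to our knowledge the only one on \eqref{swe} with irregular drift and $d\ge2$, is by Butkovsky, Gasteratos and Salins \cite{BGS}. They treat the wave and damped wave equations on bounded domains, with a noise having the same local singularity. They prove strong well-posedness for $d\le4$ and H\"older exponents larger than $\frac{2-\beta}{3-\beta}$. For $\beta>1$ they prove weak existence in every dimension when $b\in\C^{-a}$ and $a<\frac{\beta-1}{2(3-\beta)}$. Their results do not give uniqueness for any class of distributional drifts, nor for $d\ge5$. For $d=2,3$ our range strictly contains their distributional range of weak existence; see Remark \ref{torus} for the periodic setting, which is common to the two papers. As $\beta\to2$, their regularity thresholds tend to $0$ and $-1/2$, while ours tends to $-2$ in every dimension.

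\subsection{Strategy of the proof}
Throughout the paper
\[
\gamma=1-\frac\beta2,\qquad \theta=\gamma+\frac12=\frac{3-\beta}2 .
\]
Let $V$ solve the linear stochastic equation with zero data. The fluctuation of $V_t(x)$ produced during a time interval of length $r$ has size $r^\theta$, and this is what the stochastic sewing argument of \cite{BGS} exploits. At a fixed time $t>0$, however, the oscillation of $V_t$ over a distance $r$ has the larger size $r^{\gamma}$. We use only this spatial oscillation.

It makes $b(V_t)$ a distribution of regularity almost $-\gamma a$, and $\nabla b(V_t)$ one of regularity almost $-\gamma(1+a)$. We show that these bounds survive the addition of an arbitrary Sobolev function $\phi$, up to an error in a Lebesgue space. This is a spatial form of the averaging and nonlinear Young integration of Catellier and Gubinelli \cite{CG}. Here the perturbation $\phi$ may be discontinuous and unbounded, as it has to be for waves in high dimension.

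The wave propagator gains one derivative, so the nonlinear part $\phi$ of a solution belongs to $H^s$ for $s<1-\gamma a$. The difference of two solutions solves a linear wave equation whose potential has two parts. The first has regularity better than $-1/2$, and is handled in $H^{1/2}\times H^{-1/2}$. The second is the error caused by $\phi$. It lies in $L^m$, $m=\max\{2,\frac{d+1}2\}$, and is handled by the Strichartz inequality. Both requirements are met when $\gamma(1+a)<\sigma_d$. For a pathwise treatment of linear wave equations with rough potentials in dimensions one and two, see \cite{CDST}.

At time zero the field $V$ vanishes, and $b(V_t)$ may be of order $t^{-\theta a}$. We therefore work at time $t$ on cubes of side comparable with $t$. This loses nothing, and the only condition that results is $\theta a<1$.

\subsection{Plan of the paper}
In Section \ref{sec:abs} we replace the linear solution by a deterministic function and state our hypotheses. Section \ref{sec:nonlin} contains the estimates on the nonlinear term, and Section \ref{sec:uniq} the proof of existence, uniqueness and stability. These three sections use no probability. In Section \ref{sec:gauss} we check that the stochastic convolution satisfies the hypotheses almost surely. Section \ref{sec:appl} gives the results on \eqref{swe} and their optimality. Two linear estimates are proved in the appendices.

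\subsection{Notations}
We write $A\lesssim B$ if $A\le CB$, where $C$ depends only on $d,n,\beta$, on the fixed exponents and, for drifts vanishing for large $|x|$, on a bound for their support. The symbol $\fint$ denotes an average, $p'$ is the conjugate exponent of $p$, and $\Box=\partial_t^2-\Delta$. We set
\[
S(t)=\frac{\sin(t|\nabla|)}{|\nabla|},\qquad (\I f)_t=\int_0^tS(t-t')f_{t'}\,dt'.
\]

The letter $N$ ranges over $1,2,4,\dots$. Fix a smooth radial function $\varphi$ on $\R^n$, equal to $1$ for $|\eta|\le1$ and to $0$ for $|\eta|\ge2$. The blocks $g_N$ of a distribution $g$ on $\R^n$ are defined by the multipliers $\varphi(\eta)$ for $N=1$ and $\varphi(\eta/N)-\varphi(2\eta/N)$ for $N\ge2$. The norm of $\C^{-a}$ is $\sup_NN^{-a}\|g_N\|_\infty$. We call $\B_a$ the space of families $b(t,x,\cdot)\in\C^{-a}$ with jointly Borel blocks $b_N(t,x,y)$ and
\[
\|b\|_a=\sup_N\sup_{t,x,y}N^{-a}|b_N(t,x,y)|<\infty .
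\]
Bernstein's inequality gives $|\nabla^j_yb_N|\lesssim N^{a+j}\|b\|_a$. We often omit the arguments $(t,x)$.

For $t\in(0,1)$, $\ell=\ell(t)$ is the power of $2$ such that $t\in J_\ell:=[\ell,2\ell)$. The letter $P$ denotes a dyadic cube of side $\ell$ in $\R^d$. For a power of two $r$, the operator $E_r$ averages over the dyadic cubes of side $r$. For $0<s<1$ we put
\[
|f|_{p;P}=\Big(\fint_P|f|^p\Big)^{1/p},\qquad
|f|_{s,p;P}=|f|_{p;P}+\sup_{r\le\ell}(\ell/r)^s|f-E_rf|_{p;P},
\]
and we drop $P$ when it is fixed. For real $s$ we put $\|f\|_{s,\ell}=\|\langle\ell\nabla\rangle^sf\|_{L^2(\R^d)}$, where $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. The Poincar\'e inequality gives $\|f-E_rf\|_{L^2}^2\lesssim\int\min\{1,r|\xi|\}^2|\hat f|^2d\xi$. Multiplying by $(\ell/r)^{2s}$ and summing over $r\le \ell$, we find
\begin{equation}\label{cubes}
\sum_P|P|\,|f|^2_{s,2;P}\lesssim\|f\|^2_{s,\ell},\qquad 0<s<1 .
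\end{equation}

\section{The abstract equation}\label{sec:abs}
From now on $\beta\in(1,2)$, so that $0<\gamma<\frac12<\theta<1$. Given a Borel function $v:[0,1]\times\R^d\to\R^n$ and $b\in\B_a$, we consider
\begin{equation}\label{abs}
\Box\phi=b(t,x,v+\phi),\qquad\phi|_{t=0}=\partial_t\phi|_{t=0}=0 .
\end{equation}
Let $\X$ be the space of functions in $C([0,1];H^\theta)\cap C^1([0,1];H^{\theta-1})$ with zero Cauchy data at $t=0$. We write $\phi\in\X_\loc$ if $\zeta\phi\in\X$ for all $\zeta\in C_c^\infty(\R^d)$.

\begin{definition}\label{sol}
A solution to \eqref{abs} is a function $\phi\in\X_\loc$ such that $\sum_Nb_N(v+\phi)$ converges to $\Box\phi$ in the sense of distributions on $(0,1)\times\R^d$.
\end{definition}

If $b$ is bounded and continuous in $y$, the series converges boundedly to the usual composition, and we recover the usual notion. For $\phi\in\X$, interpolation gives $\|\phi_t\|_{L^2}\le\|\phi_t\|_{H^\theta}^{1-\theta}\|\phi_t\|_{H^{\theta-1}}^{\theta}=o(t^\theta)$. Therefore
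\begin{equation}\label{small}
\ell^{-\theta}\|\phi_t\|_{\theta,\ell}\ \text{ is bounded on $(0,1)$ and tends to $0$ as }t\to0 .
\end{equation}
Since $|\sin((t-t')|\xi|)|/|\xi|\lesssim\ell(t)\langle\ell(t)\xi\rangle^{-1}$ for $0<t'\le t$, we also have
\begin{equation}\label{energy}
\|(\I f)_t\|_{s,\ell(t)}\lesssim\ell(t)\int_0^t\|f_{t'}\|_{s-1,\ell(t')}\,dt',\qquad s\le1 .
\end{equation}

We now quantify the averaging effect of $v$. Fix $h>\gamma$. Given $N$ and $t$, set
\[
M=N\ell^\theta,\qquad\delta=\text{the largest power of $2$ not exceeding }\min\{1,M^{-1/h}\}.
\]

\begin{definition}
The averaging constant $K_t=K_t(b)$ is the smallest element of $[\|b\|_a,\infty]$ such that
\begin{equation}\label{av}
\Big|\fint_Q\nabla_y^jb_N(t,x,v_t(x)+y)\,dx\Big|\le K_t\,N^{a+j}\,\frac{\delta\ell}r
\end{equation}
for all $N$, all $j\in\{0,1,2\}$, all $|y|\le(N\delta)^{-1}$ and all dyadic cubes $Q$ of side $r\in[\delta\ell,\ell]$.
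\end{definition}

The function $t\mapsto K_t$ is measurable, since it suffices to consider countably many $y$. Moreover, $K_t$ is subadditive in $b$. Define
\[
m=\max\Big\{2,\frac{d+1}2\Big\},\qquad q=2m',\qquad\text{so that}\qquad\frac1m+\frac2q=1,\qquad\sigma_d=\frac2{m+2}.
\]

\begin{hypothesis}\label{H1}
The exponents $a>0$, $h>\gamma$, $s\in(\theta,1)$ and $p\in[m,\infty)$ satisfy
\begin{enumerate}[(i)]
\item $\theta a+1/p<1$;
\item $ha<1-s$;
\item $h(1+a)<\min\{\frac12,\frac2m(s-h)\}$.
\end{enumerate}
\end{hypothesis}

\begin{hypothesis}\label{H2}
The drift $b\in\B_a$ vanishes for $x$ outside a bounded set, and $K(b)\in L^p(0,1)$.
\end{hypothesis}

\begin{remark}\label{exps}
If $0<a<a_*$, then Hypothesis \ref{H1} can be fulfilled. Indeed, $a<a_*$ means that $\theta a<1$ and $\sigma:=\gamma(1+a)<2/(m+2)$. It follows that $\sigma<\frac12$, $\sigma<\frac2m(1-\sigma)$ and $1-\gamma a>\theta$. It is then enough to take $p$ large, $s$ slightly smaller than $1-\gamma a$, and finally $h$ close to $\gamma$.
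\end{remark}

We close the section with a Strichartz inequality adapted to the scale $\ell(t)$. Let $Z_\ell$ be the Banach space with norm
\[
\|\chi\|_{Z_\ell}=\|\chi\|_{1/2,\ell}+\Big(\sum_P|P|\,|\chi|^2_{q;P}\Big)^{1/2}.
\]
Test functions are dense in $Z_\ell$, and its dual norm satisfies $\|f\|_{Z^*_\ell}\le\|f\|_{s-1,\ell}$ for $s\ge\frac12$. For a function of $(t,x)$ we put
\[
[\psi]=\sup_{\ell\le1/2}\ \ell^{-1}\Big(\fint_{J_\ell}\|\psi_t\|^q_{Z_\ell}\,dt\Big)^{1/q}.
\]
Note that $\|\psi\|_{L^2((0,1)\times\R^d)}\lesssim[\psi]$. The next lemma is proved in Appendix \ref{appA}.

\begin{lemma}\label{strich}
For every $f\in L^1(0,1;H^{-1/2})$,
\[
[\I f]\lesssim\sum_{\ell\le1/2}\ell\,\Big(\fint_{J_\ell}\|f_t\|^{q'}_{Z_\ell^*}\,dt\Big)^{1/q'}.
\]
\end{lemma}

\section{Estimates on the nonlinear term}\label{sec:nonlin}
In this section the time is fixed. The following lemma passes from constant shifts, as in \eqref{av}, to Sobolev ones.

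\begin{lemma}\label{tele}
Let $P$ be a dyadic cube of side $\ell$, let $\delta\le1$ be a power of $2$, and let $A>0$. Let $g:P\times\R^n\to\R$ be Borel, of class $C^1$ in $y$, with $|g|+N^{-1}|\nabla_yg|\le A$. Assume that
\[
\Big|\fint_Qg(x,y)\,dx\Big|+N^{-1}\Big|\fint_Q\nabla_yg(x,y)\,dx\Big|\le A\,\frac{\delta\ell}r
\]
for $|y|\le(N\delta)^{-1}$ and all dyadic cubes $Q\subset P$ of side $r\ge\delta\ell$. Then, for $\nu,\tau\in(0,1)$ and $\mu\in[2,\infty)$,
\begin{equation}\label{teleest}
\Big|\fint_Pg(x,\phi(x))\,w(x)\,dx\Big|\lesssim A\Big(\delta^\tau|w|_{\tau,1}+\big(N\delta^\nu|\phi|_{\nu,2}\big)^{2/\mu}|w|_{\mu'}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\pi$ be the projection of $\R^n$ onto the closed ball of radius $(N\delta)^{-1}$. For dyadic $r\in[\delta\ell,\ell]$ set
\[
\phi^r=\pi(E_r\phi),\qquad w^r=E_rw,\qquad I_r=\fint_Pg(x,\phi^r)\,w^r\,dx .
\]
The assumption gives $|I_\ell|\le A\delta|w|_1$. If $r<\ell$, the functions $\phi^r,\phi^{2r},w^r,w^{2r}$ are constant on each dyadic cube of side $r$. Applying the assumption on each of these cubes, we get
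\[
|I_r-I_{2r}|\le2A\frac{\delta\ell}r\fint_P\Big(|w^r-w^{2r}|+\min\{1,N|\phi^r-\phi^{2r}|\}\,|w^r|\Big)dx .
\]
We use $\min\{1,z\}\le z^{2/\mu}$, H\"older's inequality, and the fact that $\pi$ is $1$-Lipschitz. This gives
\[
|I_r-I_{2r}|\lesssim A\frac{\delta\ell}r\Big((r/\ell)^\tau|w|_{\tau,1}+\big(N(r/\ell)^\nu|\phi|_{\nu,2}\big)^{2/\mu}|w|_{\mu'}\Big).
\]
Since $\tau<1$ and $2\nu/\mu<1$, the sum over $r\ge\delta\ell$ is bounded by the right-hand side of \eqref{teleest}.

It remains to compare the integral in \eqref{teleest} with $I_r$ for $r=\delta\ell$. The pointwise bounds on $g$ show that the difference is at most
\[
2A\fint_P\Big(|w-w^r|+\min\{1,N|\phi-\phi^r|\}\,|w|\Big)dx .
\]
By considering separately the points where $N\delta|\phi|\le1$ and the others, we see that
\[
\min\{1,N|\phi-\phi^r|\}\le\min\{1,N|\phi-E_r\phi|+N\delta|\phi|\}.
\]
The function $N|\phi-E_r\phi|+N\delta|\phi|$ has norm $|\cdot|_2$ at most $2N\delta^\nu|\phi|_{\nu,2}$. Another application of H\"older's inequality completes the proof.
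\end{proof}

\begin{proposition}\label{nonlin}
Let $b\in\B_a$, let $t\in(0,1)$ be such that $K_t<\infty$, and let $\phi,\tilde\phi\in H^\theta(\R^d;\R^n)$.
\begin{enumerate}[(i)]
\item Assume only that $s\in(0,1)$, $ha<1-s$ and $h(1+a)<\theta$. There is $\varepsilon>0$ such that, with $\lambda_N(t)=\min\{M,M^{-1}\}^\varepsilon$, for every finite union $D$ of dyadic cubes of side $\ell$ we have
\begin{equation}\label{size}
\|\one_D\,b_N(v_t+\phi)\|_{s-1,\ell}\lesssim K_t\,\ell^{-\theta a}\lambda_N(t)\Big(\sum_{P\subset D}|P|\,\big(1+\ell^{-\theta}|\phi|_{\theta,2;P}\big)^2\Big)^{1/2}.
\end{equation}
\item Assume Hypothesis \ref{H1}, and let $|\phi|_{s,2;P}+|\tilde\phi|_{s,2;P}\le L\ell^\theta$ for all $P$. Then
\begin{equation}\label{lip}
\sum_N\|b_N(v_t+\phi)-b_N(v_t+\tilde\phi)\|_{Z^*_\ell}\lesssim(1+L)\,K_t\,\ell^{-\theta(1+a)}\|\phi-\tilde\phi\|_{Z_\ell}.
\end{equation}
\end{enumerate}
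\end{proposition}

\begin{proof}
(i) Apply Lemma \ref{tele} to the components of $b_N(t,x,v_t(x)+y)$, with $A=CK_tN^a$, $\tau=1-s$, $\nu=\theta$ and $\mu=2$. Since $N=\ell^{-\theta}M$, we get
\[
\Big|\fint_Pb_N(v_t+\phi)\cdot w\Big|\lesssim K_t\ell^{-\theta a}\Big(M^a\delta^{1-s}+M^{1+a}\delta^\theta\,\ell^{-\theta}|\phi|_{\theta,2;P}\Big)|w|_{1-s,2;P}.
\]
If $M\ge1$, then $\delta\le M^{-1/h}$, and both $M^a\delta^{1-s}$ and $M^{1+a}\delta^\theta$ are bounded by a negative power of $M$. If $M<1$, both are at most $M^a$. We multiply by $|P|$, sum over $P\subset D$, and use the Cauchy--Schwarz inequality and \eqref{cubes} for $w$. Duality gives \eqref{size}.

(ii) Put $\psi=\phi-\tilde\phi$ and write
\[
b_N(v_t+\phi)-b_N(v_t+\tilde\phi)=\int_0^1\nabla_yb_N(v_t+\tilde\phi+z\psi)\,\psi\,dz .
\]
Let $\chi$ be a test function, and let $w$ be the product of a component of $\psi$ and a component of $\chi$. H\"older's inequality gives $|w|_{m'}\le|\psi|_q|\chi|_q$. We also have $|w-E_rw|_1\le2|w-w^*|_1$ for any $w^*$ which is constant on the dyadic cubes of side $r$. Taking for $w^*$ the product of the averages of the two factors, we obtain $|w|_{1/2,1}\lesssim|\psi|_{1/2,2}|\chi|_{1/2,2}$.

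Now apply Lemma \ref{tele} to the entries of $\nabla_yb_N$, with $A=CK_tN^{1+a}$, $\tau=\frac12$, $\nu=s$ and $\mu=m$. The average over $P$ of the difference, tested against $\chi$, is bounded by a constant times
\[
K_t\ell^{-\theta(1+a)}M^{1+a}\Big(\delta^{1/2}|\psi|_{1/2,2;P}|\chi|_{1/2,2;P}+(LM\delta^s)^{2/m}|\psi|_{q;P}|\chi|_{q;P}\Big).
\]
For $M\ge1$, Hypothesis \ref{H1}(iii) says that $M^{1+a}\delta^{1/2}$ and $M^{1+a}(M\delta^s)^{2/m}$ are bounded by a negative power of $M$. For $M<1$ they are at most $M^{1+a}$. We sum over $P$, using \eqref{cubes}, and then over $N$.
\end{proof}

Note that $\sum_N\lambda_N(t)\lesssim1$. If $b$ vanishes for large $|x|$, we can let $D$ cover its support, and \eqref{size} and \eqref{cubes} give
\begin{equation}\label{global}
\|b_N(v_t+\phi)\|_{s-1,\ell}\lesssim K_t\,\ell^{-\theta a}\lambda_N(t)\big(1+\ell^{-\theta}\|\phi\|_{\theta,\ell}\big).
\end{equation}
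Now let $\phi\in\X_\loc$. Multiplying $\phi$ by a cutoff equal to $1$ on the support of $b$ and using \eqref{small}, we obtain
\begin{equation}\label{anyphi}
\|b_N(v_t+\phi_t)\|_{s-1,\ell}\le C(\phi)\,K_t\,\ell^{-\theta a}\lambda_N(t),\qquad t\in(0,1).
\end{equation}
Under Hypotheses \ref{H1} and \ref{H2} we have $\int_0^1K_tt^{-\theta a}dt\lesssim\|K\|_{L^p}<\infty$. Hence, for every $\phi\in\X_\loc$, the series
\[
b(v+\phi):=\sum_Nb_N(v+\phi)
\]
converges absolutely in $L^1(0,1;H^{s-1})$.

\section{Path-by-path uniqueness for the nonlinear equation}\label{sec:uniq}
The estimate \eqref{lip} requires a bound on the solution on every cube $P$, not only on average over the cubes. We obtain it from the finite speed of propagation.

\begin{proposition}\label{apriori}
Assume Hypotheses \ref{H1} and \ref{H2}, and let $\phi$ solve \eqref{abs}. Then $\phi=\I(b(v+\phi))$, and
\begin{equation}\label{ap}
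\sup_P|\phi_t|_{s,2;P}\le C\ell,\qquad\|b_N(v_t+\phi_t)\|_{s-1,\ell}\le CK_t\,\ell^{-\theta a}\lambda_N(t),\qquad t\in(0,1).
\end{equation}
The constant $C$ depends on $v$, $b$ and $\phi$ only through upper bounds for $\|K\|_{L^p}$ and for the support of $b$.
\end{proposition}

\begin{proof}
The first assertion follows from the convergence of the series in $L^1(0,1;H^{s-1})$ and from uniqueness for the linear wave equation. Fix a power of two $\ell_0\le\frac12$. For $0<t<2\ell_0$ define
\[
Y(t)=\sup_D\ \ell^{-1}\Big(\frac1{|D|}\sum_{P\subset D}|P|\,|\phi_t|^2_{s,2;P}\Big)^{1/2},
\]
where $D$ ranges over the dyadic cubes of side $\ell_0$. By \eqref{cubes}, \eqref{energy} and \eqref{anyphi}, the function $Y$ is bounded.

Let $D^*$ be the cube concentric with $D$ of side $7\ell_0$. For $t<2\ell_0$, the function $\phi_t$ coincides on $D$ with $\I(\sum_N\one_{D^*}b_N(v+\phi))_t$. We apply \eqref{cubes}, \eqref{energy} and \eqref{size}. Since $s>\theta$ and $D^*$ is the union of $7^d$ cubes of side $\ell_0$, we find
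\[
Y(t)\lesssim\int_0^tK_{t'}\,(t')^{-\theta a}\big(1+(t')^{1-\theta}Y(t')\big)\,dt',
\]
with a constant independent of $\ell_0$. Gronwall's lemma bounds $Y$ in terms of $\|K\|_{L^p}$. For $t\in J_{\ell_0}$ this is the first estimate in \eqref{ap}. The second follows by inserting the first in \eqref{size}.
\end{proof}

\begin{theorem}\label{det}
Assume Hypotheses \ref{H1} and \ref{H2}. Then \eqref{abs} has exactly one solution $\phi$. It is the limit in $\X$, as $k\to\infty$, of the solutions with the bounded Lipschitz drifts $\sum_{N\le k}b_N$.

If $\tilde b$ also satisfies Hypothesis \ref{H2}, with the same $v$, and $\tilde\phi$ is the corresponding solution, then
\begin{equation}\label{stab}
\|\phi-\tilde\phi\|_{L^2((0,1)\times\R^d)}\le C\,\|K(b-\tilde b)\|_{L^p}.
\end{equation}
Here $C$ depends on $v,b,\tilde b$ only through upper bounds for $\|K(b)\|_{L^p}$, $\|K(\tilde b)\|_{L^p}$ and the two supports.
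\end{theorem}

\begin{proof}
\textbf{\textit{Step I.}} We prove \eqref{stab} for arbitrary solutions $\phi$ and $\tilde\phi$. Taking $\tilde b=b$ then gives uniqueness. We have $\psi:=\phi-\tilde\phi=\I(F+G)$, where
\[
F=b(v+\phi)-b(v+\tilde\phi),\qquad G=(b-\tilde b)(v+\tilde\phi).
\]
Write $K=K(b)$ and $K'=K(b-\tilde b)$. Propositions \ref{nonlin} and \ref{apriori} yield
\begin{equation}\label{FG}
\|F_t\|_{Z_\ell^*}\le CK_t\,\ell^{-\theta(1+a)}\|\psi_t\|_{Z_\ell},\qquad\|G_t\|_{Z^*_\ell}\le CK'_t\,\ell^{-\theta a}.
\end{equation}
For $1\le r\le p$ and any function $k$ we have $(\fint_{J_\ell}|k|^r)^{1/r}\le\ell^{-1/p}\|k\|_{L^p}$. By Hypothesis \ref{H1}(i),
\begin{equation}\label{sums}
\sum_{\ell\le1/2}\ell^{\,2-\theta(1+a)-1/p}\le\sum_{\ell\le1/2}\ell^{\,1-\theta a-1/p}<\infty .
\end{equation}
Lemma \ref{strich} and \eqref{ap} thus show that $[\phi]$ and $[\tilde\phi]$ are finite. Hence so is $X(T):=[\one_{(0,T)}\psi]$ for $0\le T\le1$.

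Let $0\le T_0<T_1\le1$. On $(0,T_1)$ we have
\[
\psi=\I\big(\one_{(0,T_0)}F+\one_{(T_0,T_1)}F+G\big).
\]
We use Lemma \ref{strich}, \eqref{FG}, H\"older's inequality in time with $1/q'=1/m+1/q$, and \eqref{sums}. The result is
\[
X(T_1)\le C\|K\|_{L^p}X(T_0)+C\|K\|_{L^p(T_0,T_1)}X(T_1)+C\|K'\|_{L^p}.
\]
Split $(0,1)$ into at most $1+(2C\|K\|_{L^p})^p$ intervals, on each of which $C\|K\|_{L^p(T_0,T_1)}\le\frac12$. Starting from $X(0)=0$ and iterating, we reach $X(1)\le C\|K'\|_{L^p}$. This proves \eqref{stab}.

\smallskip
\textbf{\textit{Step II.}} We prove existence. Picard iteration in $C([0,1];L^2)$ gives a solution $\phi^k$ of
\[
\phi^k=\I f^k,\qquad f^k=\sum_{N\le k}b_N(v+\phi^k),
\]
and $\phi^k\in\X$ because $f^k$ is bounded with bounded support. The proof of Proposition \ref{apriori} applies without change when the sum over $N$ is truncated. Thus \eqref{ap} holds for $\phi^k$, uniformly in $k$.

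In particular, the norms $\|f^k_t\|_{H^{s-1}}$ are dominated by one integrable function of $t$. Hence the pairs $(\phi^k,\partial_t\phi^k)$ are bounded in $H^s\times H^{s-1}$ and equicontinuous in $H^{s-1}\times H^{s-2}$. They are also supported in a fixed ball. Since $s>\theta$, the Arzel\`a--Ascoli theorem shows that $(\phi^k)$ is relatively compact in $\X$.

Let $\phi$ be the limit of a subsequence. Along it, $b_N(v+\phi^k)\to b_N(v+\phi)$ in $L^2$ for each $N$. By \eqref{ap} and dominated convergence, the tails of the series are small in $L^1(0,1;H^{s-1})$, uniformly in $k$. So $\phi$ solves \eqref{abs}. By Step I, the whole sequence converges.
\end{proof}

\section{Averaging properties of the stochastic convolution}\label{sec:gauss}
Let $V$ be a continuous version of the stochastic convolution $V_t=\int_0^tS(t-t')\,dW_{t'}$. Its components $V^1,\dots,V^n$ are independent and identically distributed. Each $V^i_t$ is a stationary centered Gaussian field on $\R^d$ with spectral density (see \cite{Dal})
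\begin{equation}\label{spec}
\mathfrak m_t(\xi)=c\,|\xi|^{\beta-d}\int_0^t\frac{\sin^2(t'|\xi|)}{|\xi|^2}\,dt'\ \gtrsim\ |\xi|^{\beta-d}\,t^3\langle t\xi\rangle^{-2}.
\end{equation}
By scaling, $\E|V_t(x)|^2=c'\,t^{2\theta}$.

For $(u_0,u_1)\in L^2_\loc\times H^{-1}_\loc$, let $u^{\rm lin}$ be a Borel version of the free wave $\cos(t|\nabla|)u_0+S(t)u_1\in C([0,1];L^2_\loc)$. From now on
\[
v=u^{\rm lin}+V .
\]

We need the following local nondeterminism property. A space-time version, for times bounded away from zero, is due to Lee and Xiao \cite{LX}. Since the dependence on $t$ matters here, we give the short proof in Appendix \ref{appB}.

\begin{lemma}\label{lnd}
If $0<\rho\le t\le1$ and $|x_i-x|\ge\rho$ for $i=1,\dots,k$, then
\[
{\rm Var}\big(V^1_t(x)\,\big|\,V^1_t(x_1),\dots,V^1_t(x_k)\big)\gtrsim t\rho^{2\gamma},
\]
with a constant which depends only on $d$ and $\beta$.
\end{lemma}

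Moment bounds by successive conditioning are classical in the theory of local times, see \cite{Pitt}. In the next proof one conditioning is enough.

\begin{proposition}\label{gauss}
Let $a>0$, $h>\gamma$ and $1\le p<\infty$. If $b\in\B_a$ vanishes for $x$ outside a bounded set, then
\[
\E\int_0^1K_t(b)^p\,dt\lesssim\|b\|_a^p ,
\]
uniformly in the initial data. In particular, Hypothesis \ref{H2} holds almost surely.
\end{proposition}

\begin{proof}
Assume $\|b\|_a=1$ and fix $t$. If $M<1$, then $\delta=1$, and \eqref{av} holds with a deterministic constant by Bernstein's inequality. Let then $M\ge1$, which forces $N\ge2$. Choose $h_1\in(\gamma,h)$ and set
\[
\rho=\ell M^{-1/h_1},\qquad\kappa=1/h_1-1/h>0 .
\]
Note that $\rho\le\ell$ and $\rho\le2M^{-\kappa}\delta\ell$.

Let $g(x,y)$ be an entry of $N^{-a-j}\nabla_y^jb_N(t,x,u^{\rm lin}_t(x)+y)$, $j\le2$. This function is bounded by a constant, and its spectrum in $y$ lies in $\{N/2\le|\eta|\le2N\}$. For a dyadic cube $Q$ of side $r\in[\delta\ell,\ell]$ and an even integer $k$, we put
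\[
\Xi(Q,y)=\fint_Qg(x,V_t(x)+y)\,dx,\qquad\text{so that}\qquad
\E\,\Xi(Q,y)^k=\fint_{Q^k}\E\prod_{i=1}^kg(x_i,V_t(x_i)+y)\,dx .
\]

Suppose first that some point $x_i$ is at distance at least $\rho$ from all the others. Given the values of $V_t$ at the other points, $V_t(x_i)$ is Gaussian with covariance $\varsigma^2{\rm Id}$. By Lemma \ref{lnd},
\[
N^2\varsigma^2\gtrsim N^2\ell\rho^{2\gamma}=M^{2-2\gamma/h_1}.
\]
If a bounded function has spectrum in the above annulus, convolution with this Gaussian law multiplies its supremum norm by at most $Ce^{-cN^2\varsigma^2}$ \cite[Lemma 2.4]{BCD}. So the expectation of the product is $O(\exp(-cM^{2-2\gamma/h_1}))$. Since $\rho/r\ge M^{-1/h_1}$, this is $O((\rho/r)^k)$.

In the remaining configurations, join two points when their distance is less than $\rho$. The resulting graph has no isolated vertex, so it has a spanning forest with at least $k/2$ edges. Integrating first over the leaves of each possible forest, we see that these configurations occupy a fraction $O((\rho/r)^{dk/2})$ of $Q^k$. As $d\ge2$ and $\rho\le 2r$, the two cases together give
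\begin{equation}\label{mom}
\E\,\Xi(Q,y)^k\lesssim(\rho/r)^k\lesssim M^{-k\kappa}(\delta\ell/r)^k .
\end{equation}

The map $y\mapsto\Xi(Q,y)$ has Lipschitz constant $O(N)$. Up to an error $O(\delta)$, which is $O(\delta\ell/r)$, the supremum over $|y|\le(N\delta)^{-1}$ can thus be taken over a net of mesh $\delta/N$. Such a net has $O(\delta^{-2n})$ points. There are $O((\delta\ell)^{-d})$ cubes $Q$ which meet the support of $b$. Summing \eqref{mom} over the net, the cubes and $N$, we obtain, for $k$ large,
\[
\E K_t^k\lesssim1+\ell^{-d}\sum_{N:\,M\ge1}M^{(d+2n)/h-k\kappa}\lesssim\ell^{-d}.
\]
If also $k>dp$, Jensen's inequality gives $\E K_t^p\lesssim t^{-dp/k}$, and this is integrable on $(0,1)$.
\end{proof}

\section{Applications}\label{sec:appl}
We say that $u$ solves \eqref{swe}, for a given realization of the noise, if $\phi=u-u^{\rm lin}-V$ solves \eqref{abs} in the sense of Definition \ref{sol}. We write
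\[
\Gamma_R=\{(t,x):\ 0<t<1,\ |x|<R-t\}.
\]

\subsection{Stochastic wave equations with distributional drift}

\begin{theorem}\label{main}
Let $d\ge2$, $\beta\in(1,2)$ and $0<a<a_*$, with $a_*$ as in \eqref{astar}. Let $b\in\B_a$ and $(u_0,u_1)\in L^2_\loc\times H^{-1}_\loc$.
\begin{enumerate}[(i)]
\item On an event of probability one, equation \eqref{swe} has exactly one solution $u$.
\item The solution is adapted to the completed filtration of the noise.
\item If $b^k\to b$ in $\B_a$ and $u^k$ are the corresponding solutions, then for every $R$
\[
\|u^k-u\|_{L^2(\Gamma_R)}\le C_{k,R}\,\|b^k-b\|_a,
\]
where the random variables $C_{k,R}$, $k\ge1$, are bounded in probability.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose the exponents as in Remark \ref{exps}. By Proposition \ref{gauss}, almost surely all the drifts $b^R=\one_{\Gamma_R}b$, $R=2,3,\dots$, satisfy Hypothesis \ref{H2}. We work on this event, and call $\phi^R$ the solution with drift $b^R$ given by Theorem \ref{det}.

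Suppose that $\phi\in\X_\loc$ and that $\sum_Nb_N(v+\phi)$ converges to $\Box\phi$ in the distributions on $\Gamma_R$. We claim that $\phi=\phi^R$ on $\Gamma_R$. By \eqref{anyphi}, the function $\tilde\phi=\I(b^R(v+\phi))$ is well defined and belongs to $\X$. The difference $\phi-\tilde\phi$ is a free wave in $\Gamma_R$ with zero data, so it vanishes there. Hence $b^R_N(v+\tilde\phi)=b^R_N(v+\phi)$ for every $N$, and $\tilde\phi$ solves \eqref{abs} with drift $b^R$. By uniqueness $\tilde\phi=\phi^R$, which proves the claim.

The claim implies uniqueness for \eqref{swe}. Applied to $\phi^{R+1}$, it shows that the functions $\phi^R$ can be glued into a solution on $[0,1]\times\R^d$. This proves (i). The Lipschitz approximations in Theorem \ref{det} are adapted, being limits of Picard iterates, and (ii) follows. Finally, (iii) follows from \eqref{stab} and from Proposition \ref{gauss}, applied to $\one_{\Gamma_R}b$, $\one_{\Gamma_R}b^k$ and their difference.
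\end{proof}

\begin{remark}
Mollifications of $b$ in the variable $y$ converge to $b$ in $\B_{a'}$ for all $a'>a$. Taking $a'<a_*$ in (iii), we see that the classical solutions with mollified drift converge to $u$ in probability. In particular, $u$ does not depend on the choice of $\varphi$. The restriction to the time interval $[0,1]$ is removed by the scaling $u\mapsto T^{-\theta}u(T\cdot,T\cdot)$, with $T^\theta$ a power of $2$.
\end{remark}

\begin{remark}\label{torus}
Theorem \ref{main} also holds on the unit torus for the noise $(1-\Delta)^{-(d-\beta)/4}\xi$ of \cite{BGS}, where $\xi$ is space-time white noise. Regard $V$ as a periodic field on $\R^d$. Lemma \ref{lnd} was used only for points in one cube of side at most $\frac12$, and for $\rho\le\frac12$. In this case its proof goes through with Fourier series in place of Fourier integrals. By uniqueness, the solution is periodic when the data and the drift are.
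\end{remark}

\subsection{Skew equations and bounded measurable drifts}
Finite signed measures on $\R$ belong to $\C^{-1}$, and $a_*>1$ if and only if $\beta>2-\sigma_d$. This gives the following result.

\begin{corollary}
Let $n=1$ and $2-\sigma_d<\beta<2$; for $d=2,3$ this means $3/2<\beta<2$. Then Theorem \ref{main} applies to every finite signed measure $b$, and in particular to the skew stochastic wave equation $\Box u=c\,\delta_0(u)+\dot W$, $c\in\R$.
\end{corollary}

When the drift is a bounded function, no regularity has to be imposed on the solution. We treat null sets by approximation with open sets, as Davie does in \cite{Davie}.

\begin{corollary}
Let $2-2\sigma_d<\beta<2$ and let $b:\R^n\to\R^n$ be bounded and Borel. Then, almost surely, there is exactly one Borel function $u$, up to Lebesgue null sets, such that $u=u^{\rm lin}+V+\I(b\circ u)$. It is the solution given by Theorem \ref{main}.
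\end{corollary}

\begin{proof}
Fix $0<a<\min\{1,a_*\}$ and exponents as in Remark \ref{exps}. Then $b\in\C^{-a}$. Moreover $\I f\in\X_\loc$ for every bounded $f$. So it suffices to show that, almost surely, $\sum_Nb_N(v+\phi)=b\circ(v+\phi)$ in distributions for all $\phi\in\X_\loc$.

The partial sums of $\sum_Nb_N$ are uniformly bounded, and converge to $b$ outside a Lebesgue null set $\mathcal N\subset\R^n$. We must therefore prove that $\{v+\phi\in\mathcal N\}$ is a null set.

Take open sets $O_k\supset\mathcal N$ with $|O_k|\le1/k$, and continuous functions $0\le g_{k,i}\uparrow\one_{O_k}$ as $i\to\infty$. We view them as the first component of a drift. Young's inequality gives $\|g_{k,i}\|_a\lesssim\|g_{k,i}\|_{L^{n/a}}\le k^{-a/n}$. Let $\chi\ge0$ be a test function supported in the ball of radius $R-1$. By \eqref{anyphi},
\[
\int_0^1\!\!\int g_{k,i}(v+\phi)\,\chi\,dx\,dt\le C(\phi,\chi)\,\|K(\one_{\Gamma_R}g_{k,i})\|_{L^p}.
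\]
By Proposition \ref{gauss} and Fatou's lemma, $\liminf_k\liminf_i\|K(\one_{\Gamma_R}g_{k,i})\|_{L^p}=0$ for all integers $R$, on an event of probability one which does not depend on $\phi$. Monotone convergence in $i$ concludes the proof.
\end{proof}

\subsection{Optimality of the exponent}

\begin{theorem}\label{sharp}
Let $d\ge2$, $n\ge1$, $u_0=u_1=0$ and $a=2/(3-\beta)$. Let $\mathbf e$ be the first basis vector of $\R^n$.
\begin{enumerate}[(i)]
\item Let $\beta\in(1,2)$ and $N_j=2^{2^j}$. The drift
\[
b(y)=\mathbf e\sum_{j\ge1}N_j^a\cos(N_jy_1)
\]
belongs to $\C^{-a}$, and almost surely \eqref{swe} has no solution.
\item Let $\beta\in(3-\sqrt2,2)$. The smooth drifts $b^N(y)=\mathbf e\,N^a\cos(Ny_1)$ tend to $0$ in $\C^{-a'}$ for every $a'>a$. However, the corresponding solutions $u^N$ do not converge to $V$ in probability in $L^2_\loc([0,1]\times\R^d)$.
\end{enumerate}
\end{theorem}

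\begin{proof}
Here $\theta a=1$ and $a>1$. With our choice of $\varphi$, the function $\cos(Ny_1)$ coincides with its $N$-th block, and its other blocks vanish. This gives the assertions on the regularity of the drifts. Fix $\chi\ge0$ smooth, supported in the unit ball, with integral $1$. We write $\langle f,\chi\rangle$ for the pairing of $\chi$ with the first component of $f$. The averaging constants below are those of the drifts multiplied by $\one_{\Gamma_3}$.

(i) Since $\gamma a=\gamma/\theta<\frac12$, Proposition \ref{nonlin}(i) applies with $s=\frac12$ and $h$ close to $\gamma$. By Proposition \ref{gauss}, almost surely $K\in L^p$ for all $p<\infty$. Suppose that, for such a realization, there is a solution $u=V+\phi$. By \eqref{anyphi},
\begin{equation}\label{blocks}
|\langle b_N(u_t),\chi\rangle|\le C(\phi)\,K_t\,t^{-1}\lambda_N(t).
\end{equation}
Fix $\eta\in(0,1)$, and set $t_j=\eta N_j^{-a}$ and $I_j=[t_j,2t_j]$. Testing the equation against $\chi$, we get
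\begin{equation}\label{kick}
\sum_i\int_{I_j}\langle b_{N_i}(u_t),\chi\rangle\,dt=\langle\partial_t\phi_t,\chi\rangle\Big|_{t_j}^{2t_j}-\int_{I_j}\langle\phi_t,\Delta\chi\rangle\,dt\longrightarrow0,\qquad j\to\infty,
\end{equation}
because $\phi\in\X_\loc$.

The terms with $i<j$ contribute at most $t_j\sum_{i<j}N_i^a$, which tends to $0$. For $i>j$ and $t\in I_j$ we have $N_i\ell^\theta\ge c_\eta N_i/N_j\ge c_\eta N_i^{1/2}$. By \eqref{blocks}, these terms contribute $O(t_j^{-1/p}N_j^{-\varepsilon})$, which tends to $0$ if $a/p<\varepsilon$. For $i=j$ we use $\cos z\ge1-z^2/2$ and \eqref{small}:
\[
\int_{I_j}\langle b_{N_j}(u_t),\chi\rangle\,dt\ge\eta\,(1-X_j-o(1)),\qquad X_j:=N_j^2\fint_{I_j}\int|V_t|^2\chi\,dx\,dt .
\]
Hence \eqref{kick} forces $\liminf_jX_j\ge1$. But $\E X_j\lesssim N_j^2t_j^{2\theta}=\eta^{2\theta}$. By Fatou's lemma and Markov's inequality, the event $\{\liminf_jX_j\ge1\}$ has probability $O(\eta^{2\theta})$. Letting $\eta\to0$, we conclude that solutions exist only on a null set.

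(ii) Now $\gamma(1+a)<\frac12$, so Proposition \ref{nonlin}(i) applies with $s=\theta$ and $h$ close to $\gamma$. By finite speed of propagation we may replace $\phi=u^N-V$, on $\Gamma_3$, by the solution with drift $\one_{\Gamma_3}b^N$. For every $p$, the norms $\|K\|_{L^p}$ are bounded in probability, uniformly in $N$. Fix $\eta>0$ with $1-a+3a\eta<0$, and put $t_N=N^{(\eta-1)a}$. We treat separately the times after and before $t_N$.

Let $k_t=K_tt^{-1}\lambda_N(t)$. Summing over the intervals $J_\ell$, we find for $p$ large
\[
\int_0^1k_t\,dt\lesssim\|K\|_{L^p}N^{a/p},\qquad\int_{t_N}^1k_t\,dt\lesssim\|K\|_{L^p}N^{a/p-\eta\varepsilon},\qquad\int_0^1k_t\,t^{1-\theta}dt\lesssim\|K\|_{L^p}.
\]
By \eqref{energy} and \eqref{global}, the bounded function $Y(t)=\ell^{-1}\|\phi_t\|_{\theta,\ell}$ satisfies
\[
Y(t)\lesssim\int_0^tk_{t'}\big(1+(t')^{1-\theta}Y(t')\big)dt'.
\]
Gronwall's lemma gives $Y\le C(\|K\|_{L^p})N^{a/p}$. Using \eqref{global} again and taking $2a/p<\eta\varepsilon$, we get
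\[
\int_{t_N}^1|\langle b^N(u^N_t),\chi\rangle|\,dt\le C(\|K\|_{L^p})\,N^{2a/p-\eta\varepsilon}\longrightarrow0\quad\text{in probability}.
\]

On $(0,t_N)$ we use the elementary bound $\|\phi_t\|_{L^2}\lesssim N^at^2$. It gives
\[
\int_0^{t_N}|\langle b^N(u^N_t)-b^N(V_t),\chi\rangle|\,dt\lesssim N^{1+2a}t_N^3=N^{1-a+3a\eta}\longrightarrow0 .
\]
Consider $\xi_N=\int_0^{t_N}\langle b^N(V_t),\chi\rangle\,dt$. Its mean is
\[
\E\,\xi_N=\int_0^{t_N}N^ae^{-cN^2t^{2\theta}}dt\longrightarrow\int_0^\infty e^{-cz^{2\theta}}dz>0 .
\]
Lemma \ref{lnd} with $\rho=t$ shows that $\E(\int\cos(NV^1_t)\chi\,dx)^2\lesssim t^d+e^{-cN^2t^{2\theta}}$. Hence $\|\xi_N\|_{L^2(\Omega)}\lesssim N^at_N^2+1$ is bounded, and $\xi_N$ does not tend to $0$ in probability.

Finally, let $\vartheta$ be smooth on $[0,1]$, equal to $1$ near $0$ and to $0$ near $1$. The above estimates give
\[
\int_0^1\langle u^N_t-V_t,\Box(\vartheta\chi)\rangle\,dt=\int_0^1\vartheta(t)\langle b^N(u^N_t),\chi\rangle\,dt=\xi_N+o(1)
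\]
in probability. So $u^N-V$ does not tend to $0$.
\end{proof}

\appendix
\section{Strichartz estimates at the scale of time}\label{appA}

\begin{proof}[Proof of Lemma \ref{strich}]
We use two known results.
\begin{enumerate}[(a)]
\item A free wave $w$ with data $(w_0,w_1)$ satisfies
\[
\|w\|_{L^q([0,2]\times\R^d)}\lesssim\|w_0\|_{H^{1/2}}+\|w_1\|_{H^{-1/2}}.
\]
For $d\ge3$ we have $q=2(d+1)/(d-1)$, and this is the inequality of Strichartz \cite{Str}, with Bernstein's inequality for the low frequencies. For $d=2$ we have $q=4$, and it follows from the Sobolev embedding.
\item Let $X,X_1$ be Banach spaces and $k(t,t')$ a continuous kernel with values in $L(X,X_1)$. If $f\mapsto\int_Jk(\cdot,t')f_{t'}dt'$ has norm at most $A$ from $L^{q'}(J;X)$ to $L^q(J;X_1)$, and $2<q<\infty$, then the operator with kernel $\one_{t'<t}\,k(t,t')$ has norm at most $C_qA$. This is the Christ--Kiselev lemma, see \cite{CK} and \cite[Lemma 2.4]{Tao}.
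\end{enumerate}
Define the self-adjoint multipliers
\[
U_1^\ell(t)=\cos(t|\nabla|)\langle\ell\nabla\rangle^{-1/2},\qquad U_2^\ell(t)=\ell^{-1}S(t)\langle\ell\nabla\rangle^{1/2}.
\]
We claim that
\begin{equation}\label{hom}
\Big(\fint_{J_\ell}\|U_i^\ell(t)g\|^q_{Z_\ell}\,dt\Big)^{1/q}\lesssim\|g\|_{L^2},\qquad i=1,2 .
\end{equation}
By scaling we may take $\ell=1$. The $H^{1/2}$ part of the norm is bounded by Plancherel's theorem. For the other part, let $\zeta_P$ be the translates of one smooth cutoff, with $\zeta_P=1$ within distance $3$ of the unit cube $P$. By (a) and finite speed of propagation,
\[
\sum_P\|w\|^2_{L^q([0,2]\times P)}\lesssim\sum_P\big(\|\zeta_Pw_0\|^2_{H^{1/2}}+\|\zeta_Pw_1\|^2_{H^{-1/2}}\big)\lesssim\|w_0\|^2_{H^{1/2}}+\|w_1\|^2_{H^{-1/2}}.
\]
The last inequality is elementary for $H^1$, and for $H^{-1}$ by writing an element as $g_0+{\rm div}\,g_1$ with $g_0,g_1\in L^2$. It follows for $H^{\pm1/2}$ by interpolation. Minkowski's inequality now gives \eqref{hom}.

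Put $\mathfrak f_\ell=\ell\,(\fint_{J_\ell}\|f_t\|^{q'}_{Z_\ell^*}dt)^{1/q'}$. If $\ell'\le\ell$, then $U_i^\ell(t')$ is the product of $U_i^{\ell'}(t')$ and a multiplier which is bounded by $1$ and independent of $t'$. Hence the dual form of \eqref{hom}, at scale $\ell'$, gives
\[
\Big\|\int_{J_{\ell'}}U_i^\ell(t')f_{t'}\,dt'\Big\|_{L^2}\lesssim\mathfrak f_{\ell'}.
\]
Since $S(t-t')=\ell\,\big(U_2^\ell(t)U_1^\ell(t')-U_1^\ell(t)U_2^\ell(t')\big)$, a second use of \eqref{hom} yields
\begin{equation}\label{inhom}
\ell^{-1}\Big(\fint_{J_\ell}\Big\|\int_{J_{\ell'}}S(t-t')f_{t'}\,dt'\Big\|^q_{Z_\ell}dt\Big)^{1/q}\lesssim\mathfrak f_{\ell'},\qquad\ell'\le\ell .
\end{equation}

For $\ell'=\ell$ we need the same bound with the inner integral restricted to $t'<t$. Estimate \eqref{inhom} holds, with the same constant, for the kernel $S(t-t')\one_{|\nabla|\le R}$, which is continuous with values in $L(Z_\ell^*,Z_\ell)$. We apply (b) to this kernel and let $R\to\infty$, using Fatou's lemma. Summing over $\ell'\le\ell$ completes the proof.
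\end{proof}

\section{Proof of Lemma \ref{lnd}}\label{appB}
\begin{proof}
We use the test function argument of \cite{Pitt,LX}. Let $\zeta$ be smooth, supported in the open unit ball, with $\zeta(0)=1$, and let $\zeta_\rho=\zeta((\cdot-x)/\rho)$. For real numbers $c_1,\dots,c_k$, put $\nu=\delta_x-\sum_ic_i\delta_{x_i}$. Then $\int\zeta_\rho\,d\nu=1$. By Fourier inversion and the Cauchy--Schwarz inequality,
\[
1\lesssim\int|\hat\nu|^2\,\mathfrak m_t\,d\xi\ \int\frac{|\hat\zeta_\rho|^2}{\mathfrak m_t}\,d\xi .
\]
The first factor is the variance of $V^1_t(x)-\sum_ic_iV^1_t(x_i)$. For the second we use \eqref{spec} and $\langle t\xi\rangle\le(t/\rho)\langle\rho\xi\rangle$:
\[
\int\frac{|\hat\zeta_\rho|^2}{\mathfrak m_t}\,d\xi\lesssim\frac{\rho^{2d}}{t\rho^2}\int|\hat\zeta(\rho\xi)|^2\,|\xi|^{d-\beta}\langle\rho\xi\rangle^2\,d\xi\lesssim\frac1{t\rho^{2-\beta}} .
\]
The conditional variance is the infimum of the first factor over $c_1,\dots,c_k$, and $2-\beta=2\gamma$.
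\end{proof}

\end{document}
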